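\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Znc}{\mathcal{Z}^{\mathrm{NCDT}}}
\newcommand{\Ztv}{\mathcal{Z}^{\mathrm{TV}}}
\newcommand{\Zcl}{\mathcal{Z}^{\mathrm{cl}}}
\newcommand{\hgr}{h^{\mathrm{gr}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\title{Noncommutative Donaldson-Thomas invariants and the topological vertex for toric Calabi-Yau $3$-folds with compact divisors}
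\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Szendr\H{o}i's formula writes the generating function of noncommutative Donaldson-Thomas invariants of the conifold as a product of two topological vertex partition functions, taken at $Q$ and at $Q^{-1}$.
We extend this formula to toric Calabi-Yau $3$-folds with compact divisors.
Each factor is replaced by its Fourier transform over the lattice of compact divisors, and the change of variables is read off from an infinite product of explicit matrices.
When the toric diagram has no preferred direction, the vertex is taken on a cyclic quotient.
In particular, we get a formula for colored plane partitions for every finite abelian subgroup of $\mathrm{SL}_3(\C)$.
\end{abstract}

\section*{Introduction}
An affine toric Calabi-Yau $3$-fold $X$ has crepant resolutions of two kinds, and each kind has its own counting theory.
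The Donaldson-Thomas invariants of a toric crepant resolution $Y\to X$ are computed by the topological vertex (\cite{AKMV,MNOP}). We write $\Ztv(Q)$ for their reduced generating function.
A dimer model gives a noncommutative crepant resolution, whose noncommutative Donaldson-Thomas invariants count molten crystals (\cite{Sz,MR,OY}).
We write $\Znc$ for the generating function of their Euler characteristic version\footnote{Each virtual invariant equals the Euler characteristic up to an explicit sign (\cite[\S 7]{MR}).}.
It has one variable $q_f$ for each face $f$ of the dimer model, and we put $q:=\prod q_f$.

If $Y$ has no compact divisor, then
\begin{equation}\label{eq_sz}
\Znc=M(1)^{\chi(Y)}\cdot\Ztv(Q)\cdot\Ztv(Q^{-1}),
\end{equation}
where $M(1)=\prod_{m\geq 1}(1-q^m)^{-m}$ and the K\"ahler parameters $Q$ are monomials in the $q_f$ up to sign.
This covers only the $3$-folds $\{xy=z^aw^b\}$ and $\C^3/(\Z/2\Z)^2$.
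If $Y$ has $g>0$ compact divisors, then the left-hand side has $g$ more variables than the right-hand side.
The relation between the two theories is then expected to involve wall-crossing (\cite{OY}) with sheaves on the compact divisors, and to our knowledge no analog of \eqref{eq_sz} has been known.

In this paper we prove such an analog.
We supply the missing variables $\eta$ by a Fourier transform over the lattice of compact toric divisors $D$:
\[
\T(Q,\eta):=\sum_{D}\eta^D\cdot\Zcl_D(Q)\cdot\Ztv(Qq^D).
\]
Here $\Zcl_D(Q)$ is an explicit monomial, equal to $\pm Q^{-D^2/2}q^{-D^3/6}$ up to a rescaling of $\eta$ (\S\ref{subsec_fourier}).
The main result (Theorem \ref{thm_main}) is
\begin{equation}\label{eq_main}
\Znc=M(1)^{\chi(Y)}\cdot\T(Q,\eta)\cdot\T(Q^{-1},\eta^\vee),
\end{equation}
where
\begin{itemize}
\item both Fourier series converge absolutely,
\item $Q$ and $\eta$ are given by zeros and residues of minors of the normalized product $\prod_{t\in\Z}\Phi(q^tz)$ of the transfer matrices of the dimer model (\S\ref{subsec_change}), and
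\item $\eta^\vee/\eta$ is a monomial in $Q$ up to sign.
\end{itemize}
For example, for local $\PP^1\times\PP^1$ we have $\eta^\vee=\eta$ and
\[
\T(Q,\eta)=\sum_{d\in\Z}\eta^d\,(Q_{\mathrm b}Q_{\mathrm f})^{d^2}q^{(d-4d^3)/3}\,\Ztv(Q_{\mathrm b}q^{-2d},Q_{\mathrm f}q^{-2d}).
\]

The scope of the formula is as follows.
\begin{itemize}
\item We use the dimer models which we call {\it fences}, with an arbitrary framing vertex. Every $X$ has a fence (Proposition \ref{prop_fence}), and the dimer models of all abelian quotients $\C^3/G$ are fences.
\item If the polygon of $X$ has a preferred direction, then \eqref{eq_main} holds with $Y$ a resolution of $X$. For $g=0$ it is \eqref{eq_sz}.
\item For an arbitrary $X$, it holds with $Y$ a resolution of an explicit quotient $X/(\Z/\ell\Z)$ and with $q^\ell$ in place of $q$ (Corollary \ref{cor_all}). This includes plane partitions colored by $i+j+k$ modulo $3$ (Example \ref{ex_z3}).
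\end{itemize}
We do not treat refined or open invariants.

\smallskip
The earlier works closest to ours are the following.
\begin{itemize}
\item For the conifold, \eqref{eq_sz} was conjectured by B. Szendr\H{o}i (\cite{Sz}) and proved by B. Young (\cite{Y}). The orbifold cases are due to Young and J. Bryan (\cite{YB}).
\item K. Nagao and H. Nakajima derived it from wall-crossing (\cite{NN}). Nagao extended it to $\{xy=z^aw^b\}$ (\cite{N1}), and then to refined open invariants (\cite{N2,N3}). The M-theory derivation in \cite{AOVY} also assumes that there is no compact divisor.
\item S. Mozgovoy and M. Reineke gave the crystal description of $\Znc$ for general dimer models (\cite{MR}). The recent preprint \cite{Tsys} counts colored plane partitions by means of $T$-systems.
\item The series $\T$ is the dual partition function of \cite{NO}, proposed in \cite{BGM} as a tau function for cluster dynamics. M. Semenyakin argued for local $\PP^1\times\PP^1$ that one copy of $\T$ arises from dimers in a scaling limit (\cite{Se}). Formula \eqref{eq_main} involves no limit.
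\item Isomonodromic tau functions have been written as Szeg\H{o}-Widom constants and expanded into Nekrasov sums by Cauchy determinants (\cite{GL,CGL}; see \cite{Ga,DR} for $q$-Painlev\'e equations). We borrow this method of expansion. Our symbol is different: it is the whole connection matrix, and its Szeg\H{o}-Widom constant is a product of two such sums.
\end{itemize}

In \S\ref{sec_pre} we define $\T$, and in \S\ref{sec_dimer} we define $\Znc$.
In \S\ref{sec_transfer} we show that $\Znc$ is the Szeg\H{o}-Widom constant of the connection matrix $C(z)$ of a linear $q$-difference equation.
In \S\ref{sec_widom} we factor this constant by the Gauss decomposition of $C(z)$. The factors are an infinite product and two determinants, which are exchanged by $z\mapsto q/z$.
Finally, in \S\ref{sec_vertex} we identify the two determinants with the two Fourier series.

\subsection*{Notation}
The variables $q_f$ are complex numbers with $0<|q_f|<1$. We put
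\[
\theta^+(z):=\prod_{j\geq 0}(1-q^jz),\quad \theta^-(z):=\prod_{j\geq 1}(1-q^j/z),\quad M(x):=\prod_{m\geq 1}(1-xq^m)^{-m}
\]
and $\theta:=\theta^+\theta^-$, so that $\theta(qz)=-z^{-1}\theta(z)$ and $\theta(q/z)=\theta(z)$.
Binomial coefficients are polynomials in the upper entry.
The {\it residue} of a function $F$ always means that of $F(z)\,dz/z$.

\section{Preliminaries}\label{sec_pre}
\subsection{Polygons and resolutions}\label{subsec_polygon}
\subsubsection{}
Let $P$ be a convex lattice polygon whose projection to the horizontal axis is $[0,n]$, and let $X$ be the associated affine toric Calabi-Yau $3$-fold.
Let $\mu_k$ (resp.\ $\nu_k$) be the slope of the upper (resp.\ lower) boundary over $[k-1,k]$, and $N_k$ the length of the slice over $k$. Thus
\[
\mu_1\geq\cdots\geq\mu_n,\qquad \nu_1\leq\cdots\leq\nu_n,\qquad N_k-N_{k-1}=\mu_k-\nu_k.
\]
We say that $P$ {\it has a preferred direction} if all $\mu_k$ and $\nu_k$ are integers. We assume this in the rest of the section.

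\subsubsection{}
Let $\E_k$ be the set of the $N_k$ vertical unit segments over $k$. Put $\E:=\bigsqcup_k\E_k$ and $\E^\circ:=\bigsqcup_{0<k<n}\E_k$.
Fix a unimodular triangulation of $P$ containing $\E$, and let $Y\to X$ be the corresponding resolution.
The triangles over $[k-1,k]$ order the set $\E_{k-1}\sqcup\E_k$ from bottom to top.
We write $e<e'$ if $e$ and $e'$ belong to one such set and $e$ is the lower.

For $e\in\E_k$ and $e'\in\E_l$ we put
\[
c_{ee'}:=\begin{cases}2,&0<k=l<n,\\ 1,&k=l\in\{0,n\},\\ -1,&|k-l|=1,\\ 0,&\text{otherwise}.\end{cases}
\]
Counting triangles, we get $\chi(Y)=\sum_e c_{ee}$.

\subsubsection{}
Let $D_p\subset Y$ be the divisor of a lattice point $p\in P$.
Numbers $\xi_p\in\C^*$ define K\"ahler parameters $Q\colon H_2(Y,\Z)\to\C^*$ by $Q^\beta:=\prod_p\xi_p^{D_p\cdot\beta}$.

Let $p$ and $p'$ be the lower and the upper end of $e\in\E$, and put
\[
x_e:=-\xi_{p'}/\xi_p.
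\]
For $e<e'$, the chain of curves joining their triangles has the parameter $x_{e'}/x_e$.
For $e\in\E^\circ$, let $p_\pm$ be the third vertices of the two triangles containing $e$. Define $\varphi_e\in\Z$ by $p_-+p_+=(1-\varphi_e)p+(1+\varphi_e)p'$.
The curve corresponding to $e$ has the parameter
\[
Q_e:=\xi_{p_-}\xi_{p_+}\,\xi_p^{\varphi_e-1}\xi_{p'}^{-\varphi_e-1}.
\]

\subsection{Topological vertex}
\subsubsection{}
Put $\Sigma_e:=x_eq^\Z$ and $S_e^0:=\{x_eq^j\mid j\geq 1\}$.
A {\it Maya diagram} is a subset $S_e\subset\Sigma_e$ which differs from $S_e^0$ by a finite set.
It has the form $\{x_eq^{i-\lambda_i-m}\mid i\geq 1\}$ for a unique integer $m$, called the {\it charge}, and a unique Young diagram $\lambda$. We put
\[
\langle S_{e'},S_e\rangle:=\prod_{y\in S_{e'}}\ \prod_{x\in\Sigma_e\backslash S_e}(1-y/x).
\]
For example, $\langle S^0_{e'},S^0_e\rangle=M(x_{e'}/x_e)^{-1}$.

\subsubsection{}
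In the topological vertex formula for $Y$, the sums over the non-vertical edges can be carried out by the rules of \cite[\S 2.2]{IK}. The result is
\begin{equation}\label{eq_tv}
\Ztv(Q)=\sum_{(\lambda^e)}\ \prod_{e\in\E^\circ}\frac{\prod_{(i,j)\in\lambda^e}(-1)^{\varphi_e}Q_e\,q^{\varphi_e(j-i)}}{M(1)\,\langle S_e,S_e\rangle}\ \prod_{e<e'}\langle S_{e'},S_e\rangle^{-c_{ee'}}.
\end{equation}
The sum runs over Young diagrams $\lambda^e$ with $\lambda^e=\emptyset$ for $e\notin\E^\circ$. Here $S_e$ is the Maya diagram of $\lambda^e$ with charge $0$, and $(i,j)\in\lambda$ means $1\leq j\leq\lambda_i$.
The denominator equals the product of $(1-q^h)(1-q^{-h})$ over the hook lengths $h$ of $\lambda^e$.
For the conifold we get $M(Q)^{-1}$.
We use \eqref{eq_tv} to evaluate $\Ztv$ at complex values of $Q$.

\subsection{Fourier transform}\label{subsec_fourier}
Let $D=\sum d_pD_p$ be an integral divisor with $d_p=0$ on $\partial P$.
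We define $Qq^D$ by $\xi_p\mapsto\xi_pq^{d_p}$. For $e\in\E^\circ$ we put
\[
m_e:=d_p-d_{p'},\qquad l_e:=d_p+d_{p'}-d_{p_-}-d_{p_+}=m_e+\sum_{e'>e}c_{ee'}m_{e'},
\]
and $m_e:=0$ for the other $e$.
The shift multiplies $x_e$ by $q^{-m_e}$ and $Q_e$ by $q^{\varphi_em_e-l_e}$.
Giving $D$ is equivalent to giving integers $(m_e)_{e\in\E^\circ}$ whose sum over each $\E_k$ is zero.
Let $\kappa(D)$ be the sum of $m_em_{e'}$ over the pairs $e<e'$ with $e\in\E_{k+1}$ and $e'\in\E_k$ for some $k$.

\begin{defn}
For $\eta=(\eta_e)_{e\in\E^\circ}$ we put $\eta^D:=\prod\eta_e^{m_e}$ and
\begin{align*}
\Zcl_D(Q)&:=(-1)^{\kappa(D)}\prod_{e\in\E^\circ}\bigl((-1)^{\varphi_e+1}Q_e\bigr)^{\binom{m_e}{2}}\,x_e^{m_el_e}\,q^{\varphi_e\binom{m_e+1}{3}-l_e\binom{m_e}{2}},\\
\T(Q,\eta)&:=\sum_D\eta^D\,\Zcl_D(Q)\,\Ztv(Qq^D).
\end{align*}
\end{defn}

\begin{rem}
We have $\sum m_el_e=0$. Localization with respect to the one-parameter subgroup fixing the curves of $\E^\circ$ gives
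\[
Q^{-D^2}=\prod Q_e^{m_e^2}x_e^{2m_el_e},\qquad -D^3=\sum(\varphi_em_e^3-3l_em_e^2).
\]
So $\Zcl_D(Q)=\pm Q^{-D^2/2}q^{-D^3/6}\prod(Q_e^{-1/2}q^{-\varphi_e/6})^{m_e}$. We will not use this.
\end{rem}

\section{Dimer model}\label{sec_dimer}
\subsection{Fences}
The following graphs are those of \cite{FM} (see also \cite{GG}), together with the whirls and curls of \cite{LP}.

\subsubsection{}
Fix $n\geq 1$. A {\it layer} has a left column of white vertices $w_i$, a middle column of black vertices $b_i$ and a right column of white vertices $w'_i$ ($i\in\Z$).
It has the horizontal edges $w_ib_i$ and $b_iw'_i$, and one of the following sets of slanted edges:
\begin{itemize}
\item type $\mathsf u_k$ : $w_ib_{i+1}$ for $i\equiv k \pmod n$,
\item type $\mathsf d_k$ : $w_{i+1}b_i$ for $i\equiv k \pmod n$,
\item {\it whirl} : $w_{i+1}b_i$ for all $i$,
\item {\it curl} : $b_iw'_{i+1}$ for all $i$.
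\end{itemize}
The first two types are allowed only if $n\geq 2$.

A {\it fence} is given by a finite word of layers and an integer $\sigma$.
We glue the layers from left to right and put a copy of the result in each strip $[t,t+1]\times\mathbb{R}$ ($t\in\Z$).
The vertex $i$ at the right end of a strip is identified with the vertex $i+\sigma$ at the left end of the next strip.
The quotient by $t\mapsto t+1$ and $i\mapsto i+n$ is a bipartite graph on the torus.

A column of white vertices is called a {\it cut}, and {\it the cut $t$} is the left end of the strip $[t,t+1]$.
The face between the vertices $i$ and $i+1$ of a cut is its {\it gap $i$}.
Let $f_0$ be the gap $0$ of the cut $0$. By rotating the word and renumbering, we can make any face equal to $f_0$.

\subsubsection{}
The zigzag paths are of three kinds:
\begin{itemize}
\item the {\it $+$strands}, which run to the right along the rows, except that $\mathsf u_k$ exchanges the rows $i\equiv k$ and $i+1$;
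\item the {\it $-$strands}, which run to the left. Read from left to right, they are exchanged in the same way by $\mathsf d_k$, move down by one in a whirl and move up by one in a curl;
\item one vertical path in each whirl and in each curl.
\end{itemize}
We measure heights in units of $n$ rows.
Let $\mu_1\geq\cdots\geq\mu_n$ and $\nu_1\leq\cdots\leq\nu_n$ be the average slopes of the $+$strands and the $-$strands through the vertices $1,\ldots,n$ of the cut $0$.
Let $N_0$ be the number of curls and $N_n$ the number of whirls.
These data define a polygon $P$ as in \S\ref{subsec_polygon}.

A fence is {\it reduced} if $P$ is $2$-dimensional and no two strands of the same sign cross twice.
In this case, the rising strand at each crossing has the strictly larger slope. In particular, a strand with an integer slope returns to the same row modulo $n$ after one strip.

\begin{prop}\label{prop_fence}
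A reduced fence gives a noncommutative crepant resolution of $X$. Every convex lattice polygon comes from a reduced fence.
\end{prop}
\begin{proof}
Strands of the same sign meet at most once, strands of opposite signs run in opposite directions, and a vertical path meets each strand once.
So the graph is consistent in the sense of \cite[Definition 3.5]{IU}.
Its Jacobi algebra is therefore a noncommutative crepant resolution of the toric $3$-fold whose polygon is bounded by the classes of the zigzag paths (\cite{Br,Gu,IU,IU2}).

Given $P$, draw on the torus one closed geodesic for each primitive segment of the upper boundary, in general position.
Reading the crossings from left to right, we get a word in the $\mathsf u_k$.
The lower boundary gives a word in the $\mathsf d_k$.
Concatenate the two words, $N_n$ whirls and $N_0$ curls, and put $\sigma:=\sum\mu_k$.
\end{proof}
From now on, all fences are reduced.

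\subsection{Height functions}
\subsubsection{}
Let $\mathsf M_0$ be the perfect matching $\{b_iw_i'\}$ of the planar graph.
A {\it height function} of a perfect matching $\mathsf M$ is an integer-valued function $h$ on the faces which increases by $[a\in\mathsf M]-[a\in\mathsf M_0]$ when we cross an edge $a$ with its black end on the right.

We put a {\it particle} on each white vertex which is matched to the right. The set of particles on a cut is its {\it state}.
For the values of $h$ on the gaps of a cut, $h(i)-h(i-1)$ is $1$ if $i$ is occupied and $0$ otherwise.
The values $h$ and $h'$ on the two sides of a layer are related as follows:
\begin{itemize}
\item $\mathsf u_k$ : $h(i)-h'(i)\in\{0,1\}$ for $i\equiv k$, and $h'=h$ elsewhere,
\item $\mathsf d_k$ : $h'(i)-h(i)\in\{0,1\}$ for $i\equiv k$, and $h'=h$ elsewhere,
\item whirl : $h(i)\leq h'(i)\leq h(i+1)$,
\item curl : $h(i)\leq h'(i)\leq h(i-1)+1$.
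\end{itemize}
The difference $h'(i)-h(i)$ is the net number of particles moving down across the gap $i$.

\subsubsection{}
Take a set of $+$strands which, at every crossing in some region, contains the rising strand whenever it contains the falling one.
Let the particles follow these strands. We call the resulting height function {\it of type $+$}.
In each layer, its $h'$ is the least function compatible with $h$, and its $h$ is the greatest function compatible with $h'$.

Similarly, take a set of $-$strands which contains the falling strand whenever it contains the rising one.
It gives a height function {\it of type $-$}, with $h'(i)=h(i+1)$ in a whirl and $h'(i)=h(i-1)+1$ in a curl.
Here $h'$ is the greatest possible and $h$ is the least possible.

These least and greatest functions depend monotonically on the given one. So we get:
\begin{lem}\label{lem_compare}
Let $h_1$ be of type $+$ between two cuts and let $h$ be any height function.
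If $h\geq h_1$ on the left cut, then $h\geq h_1$ between the cuts. If $h\leq h_1$ on the right cut, then $h\leq h_1$ between the cuts.
For type $-$, the same holds with left and right exchanged.
\end{lem}

\subsection{Generating function}
\subsubsection{}
Put the state $O:=\Z_{\leq 0}$ on the cut $0$. Let its particles follow the $+$strands in the right half-plane and the $-$strands in the left half-plane.
We call this the {\it ground state}. Let $\hgr$ be its height function with $\hgr(f_0)=0$.
Since two strands cross at most once, $\hgr$ is of type $+$ on the right and of type $-$ on the left. By Lemma \ref{lem_compare},
\begin{equation}\label{eq_ground}
\begin{aligned}
&h\geq\hgr\quad\text{if }h(f_0)=0,\\
&h\leq\hgr\quad\text{if }h=\hgr\text{ outside a finite set}.
\end{aligned}
\end{equation}

\begin{defn}
We put
\[
\Znc:=\sum_h\prod_fq_f^{\hgr(f)-h(f)}.
\]
Here $h$ runs over the height functions equal to $\hgr$ outside a finite set, $f$ runs over the faces in the plane, and $q_f$ depends only on the image of $f$ in the torus.
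\end{defn}

The first line of \eqref{eq_ground} says that every face is reached from $f_0$ by a path of the dual quiver which crosses no edge of the ground state.
So the ground state is the canonical perfect matching of \cite{MR}, and the functions $\hgr-h$ correspond to the finite ideals of the poset of paths from $f_0$.
By \cite[\S\S 4--5]{MR}, $\Znc$ is the generating function of the Euler characteristics of the moduli spaces of cyclic modules framed at $f_0$.

\subsubsection{}
The series $\Znc$ converges absolutely for $|q_f|<1$.
Indeed, the paths from $f_0$ form a monomial basis of a finitely generated module over the toric ring $\C[X]$.
So their poset is covered by finitely many translates of free semigroups $\Z_{\geq0}^3$.
An ideal of size $N$ is thus determined by a bounded number of plane partitions of size at most $N$, and there are $e^{O(N^{2/3})}$ such ideals.

\section{Transfer matrices and the connection matrix}\label{sec_transfer}
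Until Corollary \ref{cor_all}, we assume that $P$ has a preferred direction.
The use of transfer matrices for crystals goes back to \cite{OR}; see \cite{BD} for block Toeplitz matrices in periodic dimer models.

\subsection{Transfer matrices}
\subsubsection{}
We identify a matrix $(g_{ij})_{i,j\in\Z}$ satisfying $g_{i+n,j+n}=g_{ij}$ with its symbol
\[
g(z):=\Bigl(\sum_mg_{i+mn,j}\,z^m\Bigr)_{1\leq i,j\leq n}.
\]
The entry $g_{ij}$ is the weight of a move from $i$ to $j$.
Let $\NN_+$ (resp.\ $\NN_-$) be the group of lower (resp.\ upper) unitriangular such matrices. Their symbols are power series in $z$ (resp.\ $z^{-1}$).

Choose edge weights on the torus, which are Laurent monomials in the $q_f$ ($f\neq f_0$), so that lowering the height of a face $f\neq f_0$ multiplies the weight of a matching by $q_f$.
Up to gauge, they consist of weights $y$ on the slanted edges and weights for the particles at the end of the strip.
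The four kinds of layers have the matrices
\[
1+y\sum_{i\equiv k}E_{i,i+1},\qquad 1+y\sum_{i\equiv k}E_{i+1,i},\qquad 1+J,\qquad (1-J)^{-1},
\]
where $J=\sum y_iE_{i+1,i}$. The end of the strip has a matrix of the form $\sum y_iE_{i,i+\sigma}$.
Let $\Phi(z)$ be the product of these matrices from left to right. It is a rational function of $z$.

In the strip $[t,t+1]$ we use the weights given by $\Phi(q^tz)$.
This multiplies the weights of the translates of $f_0$ by $q$ and does not change the other faces.
Now every face $f$ has the weight $q_f$.

\subsubsection{}
Define a monomial matrix $\Phi_+$ as follows. In the product $\Phi$, replace the blocks of each $\mathsf u_k$ by $\left(\begin{smallmatrix}0&y\\-1/y&0\end{smallmatrix}\right)$ and the other layers by $1$.
Define $\Phi_-$ by replacing the blocks of each $\mathsf d_k$ by $\left(\begin{smallmatrix}0&-1/y\\y&0\end{smallmatrix}\right)$, each $\mathsf u_k$ by $1$, each whirl by $J$ and each curl by $-J^{-1}$. We have
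\[
\begin{pmatrix}1&y\\0&1\end{pmatrix}=\begin{pmatrix}1&0\\1/y&1\end{pmatrix}\begin{pmatrix}0&y\\-1/y&0\end{pmatrix}\begin{pmatrix}1&0\\1/y&1\end{pmatrix},
\]
and Bruhat cells multiply along reduced words. Hence
\begin{equation}\label{eq_bruhat}
\Phi\in\NN_\pm\Phi_\pm\NN_\pm,
\end{equation}
where $\Phi$ is expanded at $z=0$ for the sign $+$ and at $z=\infty$ for the sign $-$.

The matrix $\Phi_\pm$ moves particles along the $\pm$strands, so its symbol is diagonal.
Choose orderings $(i_k)$ and $(j_k)$ of $\{1,\ldots,n\}$ such that
\[
\Phi_-(z)_{i_ki_k}=\alpha_kz^{-\nu_k},\qquad \Phi_+(z)_{j_kj_k}=\beta_kz^{-\mu_k}\qquad(\alpha_k,\beta_k\in\C^*).
\]
Index the whirls by $\E_n$ and the curls by $\E_0$ in any way. Define $x_e$ for these $e$ by writing their determinants as $1-z/x_e$ and $(1-z/x_e)^{-1}$ respectively.

\begin{lem}\label{lem_ineq}
The following numbers have absolute value strictly between $|q|$ and $|q|^{-1}$: the ratio $\alpha_k/\alpha_l$ if $\nu_k=\nu_l$, the ratio $\beta_k/\beta_l$ if $\mu_k=\mu_l$, and the ratio $x_e/x_{e'}$ if $e,e'\in\E_0\sqcup\E_n$.
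\end{lem}
\begin{proof}
Up to sign, each is the ratio of the alternating products of edge weights along two parallel closed zigzag paths which do not cross.
The two paths cut the torus into two annuli. Up to sign and inversion, the ratio is the product of the $q_f$ over the annulus not containing $f_0$.
\end{proof}

\subsection{Half-planes}
\subsubsection{}
We put
\[
\mathcal A:=\Phi_-\cdot(\NN_+\cap\Phi_-^{-1}\NN_-\Phi_-),\qquad \mathcal B:=(\NN_-\cap\Phi_+\NN_+\Phi_+^{-1})\cdot\Phi_+.
\]
Multiplication gives bijections $\mathcal A\times\NN_-\to\NN_-\Phi_-\NN_-$ and $\NN_+\times\mathcal B\to\NN_+\Phi_+\NN_+$.
In the orderings $(i_k)$ and $(j_k)$ respectively, the elements of $\mathcal A$ and $\mathcal B$ have the form
\begin{equation}\label{eq_AB}
A=\diag(\alpha_kz^{-\nu_k})\cdot A',\qquad B=B'\cdot\diag(\beta_kz^{-\mu_k}).
\end{equation}
Here $A'$ and $B'$ have ones on the diagonal, and for $k\neq l$
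\begin{itemize}
\item $A'_{kl}$ is zero unless $\nu_k>\nu_l$, and is a polynomial in $z$ of degree at most $\nu_k-\nu_l$,
\item $B'_{kl}$ is zero unless $\mu_k>\mu_l$, and is a polynomial in $z^{-1}$ of degree at most $\mu_k-\mu_l$.
\end{itemize}
In particular, $A$ is lower triangular and $B$ is upper triangular. This is a variant of the normal form of \cite{BG}.

By \eqref{eq_bruhat}, we can define $C_\pm^{(t)}\in\NN_\pm$, $A_t\in\mathcal A$ and $B_t\in\mathcal B$ by $C_\pm^{(0)}=1$ and
\begin{equation}\label{eq_rec}
\begin{aligned}
\Phi(z)\,C_+^{(t)}(qz)&=C_+^{(t+1)}(z)\,B_t(z),\\
C_-^{(t)}(z)\,\Phi(z)&=A_t(z)\,C_-^{(t+1)}(qz).
\end{aligned}
\end{equation}
Then we have
\begin{equation}\label{eq_prod}
\Phi(z)\cdots\Phi(q^{t-1}z)=C_+^{(t)}B^{(t)},\qquad \Phi(q^{-t}z)\cdots\Phi(q^{-1}z)=A^{(t)}C_-^{(t)},
\end{equation}
where $B^{(t)}:=B_{t-1}(z)\cdots B_0(q^{t-1}z)$ and $A^{(t)}:=A_0(q^{-t}z)\cdots A_{t-1}(q^{-1}z)$.

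\subsubsection{}
Let $S$ be a state obtained from $O$ by moving finitely many particles.
For a unitriangular $g$, let $g[S,O]$ denote the minor with rows $S$ and columns $O$. It reduces to a finite determinant.

\begin{lem}\label{lem_half}
Consider the finite modifications of the ground state between the cuts $0$ and $t$ which have the state $S$ on the cut $0$ and are unchanged on the cut $t$.
Their total weight, divided by the weight of the ground state, is $C_+^{(t)}[S,O]$.
The same holds for the cuts $-t$ and $0$ with $C_-^{(t)}[O,S]$.
\end{lem}
\begin{proof}
The group $\mathrm{GL}_n(\C((z)))$ acts projectively on the span of the semi-infinite wedges $\langle S|$ (see \cite{KR}).
The weights of the local configurations in a layer are the matrix elements of an operator representing the matrix of that layer.
Let $O_t$ be the ground state on the cut $t$.
Up to a factor independent of $S$, the total weight is then $\langle S|C_+^{(t)}B^{(t)}|O_t\rangle$.

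The matrix $B^{(t)}$ is an element of $\NN_-$ times a monomial matrix which moves $O$ to $O_t$.
No state other than $O$ reaches $O$ by upward moves. So the total weight is proportional to $C_+^{(t)}[S,O]$.
For $S=O$ this minor is $1$, and the ground state is the only configuration by \eqref{eq_ground}.

For the left half-plane we reflect the picture and transpose the matrices.
Here we use $1+J=J(1+J^{-1})$ and $(1-J)^{-1}=-J^{-1}(1-J^{-1})^{-1}$: the reflection of a whirl or a curl is a layer of the same kind, up to a shift of the rows.
\end{proof}

\subsection{Connection matrix}
\subsubsection{}
\begin{prop}\label{prop_limit}
The limits $C_\pm:=\lim C_\pm^{(t)}$, $A:=\lim A_t$ and $B:=\lim B_t$ exist and depend holomorphically on the weights.
The matrix $C_+$ is holomorphic and invertible on $\C$ away from the points $x_eq^{-j}$ \textup{(}$j\geq 0$\textup{)}, and $C_-$ is so on $\PP^1\backslash\{0\}$ away from the points $x_eq^j$ \textup{(}$j\geq1$\textup{)}, where $e\in\E_0\sqcup\E_n$.
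The product $C:=C_-C_+$ satisfies
\begin{equation}\label{eq_conn}
A(z)\,C(qz)=C(z)\,B(z).
\end{equation}
Put $\Theta_0(z):=\prod_{e\in\E_0}\theta(z/x_e)$. Then $\Theta_0$ times any minor of $C$ is holomorphic on $\C^*$, and $\Theta_0\det C=\prod_{e\in\E_n}\theta(z/x_e)$.
\end{prop}
\begin{proof}
Lemma \ref{lem_half} also applies with $\Z_{\leq j}$ in place of $O$, that is, with the framing at the gap $j$.
So each entry $(C_\pm^{(t)})_{ij}$ is a Laurent polynomial in the $q_f$ with non-negative coefficients, and these coefficients increase with $t$.

Let the weights be positive.
The product $(C_-^{(t)})_{j,j+1}(C_+^{(t)})_{j+1,j}$ is a partial sum of the convergent series $\Znc$ for the gap $j$.
It is positive for large $t$, since we can lower that face alone. Hence both factors are bounded.
The minor of $C_+^{(t)}$ with rows $j+1,i$ and columns $j,j+1$ is non-negative by Lemma \ref{lem_half}. This means
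\[
(C_+^{(t)})_{ij}\leq(C_+^{(t)})_{i,j+1}\,(C_+^{(t)})_{j+1,j}\qquad(i>j+1).
\]
So the entries are bounded by $K^{i-j}$, with $K$ independent of $t$.
Thus $C_+^{(t)}(z)$ converges near $z=0$. By positivity of the coefficients, the convergence is locally uniform for complex weights too.
In the same way $C_-^{(t)}$ converges near $\infty$.

By \eqref{eq_rec}, the Laurent polynomials $A_t$ and $B_t$ converge, and the convergence of $C_\pm^{(t)}$ spreads to the stated domains.
In the limit we have
\[
\Phi(z)C_+(qz)=C_+(z)B(z),\qquad C_-(z)\Phi(z)=A(z)C_-(qz).
\]
The remaining claims follow from these equations, because $1-z/x_e$ times any minor of the curl $e$ is a polynomial.
\end{proof}

\subsubsection{}
Let $\HH=\HH_+\oplus\HH_-$ be the space of $\C^n$-valued $L^2$ functions on a circle $|z|=R$, where $\HH_+$ is spanned by the non-negative powers of $z$.
Let $T(g)$ be the compression to $\HH_+$ of multiplication by $g$. We put
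\[
\mathcal{E}(g):=\det T(g)T(g^{-1}).
\]
The Szeg\H{o}-Widom theorem (\cite{W}) says the following. Suppose that $g$ is analytic on the circle and $\log\det g$ is single-valued with mean zero. Then the determinants of the finite block Toeplitz matrices of $g$ tend to $\mathcal{E}(g)$.

\begin{prop}\label{prop_widom}
If $|qx_e|<R<|x_e|$ for all $e\in\E_0\sqcup\E_n$, then $\Znc=\mathcal{E}(C)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem_half} we have $\Znc=\sum_SC_-[O,S]\,C_+[S,O]$.
By the Cauchy-Binet formula, the terms with $S\supset\Z_{\leq -nN}$ sum to $\det(C_{ij})_{-nN<i,j\leq 0}$.
Let $N\to\infty$, and note that $\det C_+(0)=\det C_-(\infty)=1$.
\end{proof}

\subsection{Change of variables}\label{subsec_change}
\subsubsection{}
From now on, we arrange the rows of $C$ in the order $(i_k)$ and the columns in the order $(j_k)$. This does not change $\mathcal{E}(C)$.
Let $\Delta_k$ be the leading $k\times k$ minor of $C$, and put $\Theta_k:=\Theta_0\Delta_k$. By \eqref{eq_prod},
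\begin{equation}\label{eq_minor}
\Delta_k(z)=\lim_{t\to\infty}\frac{\det\bigl((\Phi(q^{-t}z)\cdots\Phi(q^{t-1}z))_{i_aj_b}\bigr)_{a,b\leq k}}{\prod_{l\leq k}\prod_{s=1}^t\alpha_l\beta_l\,(q^{-s}z)^{-\nu_l}(q^{s-1}z)^{-\mu_l}}.
\end{equation}
By \eqref{eq_conn}, $\Theta_k(qz)$ is a constant multiple of $z^{-N_k}\Theta_k(z)$. So $\Theta_k$ has $N_k$ zeros modulo $q^\Z$, unless it vanishes identically.

We call the weights {\it non-degenerate} if $\Theta_k$ has only simple zeros for $0<k<n$, and $\Theta_{k-1}$ and $\Theta_k$ have no common zero for $0<k\leq n$.
The other weights form an analytic subset.

\begin{prop}\label{prop_generic}
All sufficiently small positive weights are non-degenerate.
If moreover $q_{f_0}$ is sufficiently small compared with the other weights, then each $\Theta_k$ has no zero and has winding number $0$ on the circle $|z|=q^{1/2}$.
\end{prop}
\begin{proof}
Fix $0<k<n$. We consider configurations which are invariant under $i\mapsto i+n$ and have $k$ particles per period.
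Let $h^+$ be the height function given by the $+$strands $j_1,\ldots,j_k$, and $h^-$ the one given by the $-$strands $i_1,\ldots,i_k$, both vanishing at $f_0$.
By the choice of the orderings, $h^\pm$ is of type $\pm$ everywhere.
The difference $H:=h^--h^+$ is a function on the faces of the cylinder.
It changes by at most $1$ across an edge and increases by $N_k>0$ from one strip to the next.

Multiply the numerator of \eqref{eq_minor} by the denominators of all curls, and expand it by the Cauchy-Binet formula.
We get the sum of the weights of the periodic configurations whose height is $h^-$ on the cut $-t$ and $h^++m$ on the cut $t$, for some $m\in\Z$.
(For a curl, the minor times the denominator is a complementary minor of $1-J$, which is the weight of the unique local configuration up to sign.)
A particle which passes from one period to the next permutes the $k$ particles cyclically. So the sign of a term is $(-1)^{(k-1)m}$ up to a common factor.

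For fixed $m$ and large $t$, Lemma \ref{lem_compare} shows that the greatest of these height functions is
\[
h_m:=\min(h^-,h^++m).
\]
Write the denominators of the curls on the left in the form $1-q^sx_e/z$, as in $\Theta_0$. The monomials extracted in this way, together with the denominator of \eqref{eq_minor}, give up to sign the weight of $h^-$ on the left half times the weight of $h^+$ on the right half.
Letting $t\to\infty$, we get
\[
\Theta_k\bigl((-1)^{k-1}z\bigr)=\pm\sum_m\vartheta_mz^m,\qquad\vartheta_m=\mathsf w_mF_m.
\]
Here the monomial $\mathsf w_m$ is the normalized weight of $h_m$, and $F_m$ is a convergent power series in the $q_f$ with non-negative coefficients and constant term $1$. We have
\[
\mathsf w_{m-1}\mathsf w_{m+1}/\mathsf w_m^2=\prod_{H(f)=m}q_f,
\]
and this product is not empty.

The ratio $\vartheta_{m-1}\vartheta_{m+1}/\vartheta_m^2$ has the period $N_k$ in $m$. So for small positive weights it is less than $1/4$ for all $m$.
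Put $\zeta_m:=(\vartheta_{m-1}/\vartheta_{m+1})^{1/2}$.
In the alternating sum $\sum_j\vartheta_j(-\zeta_m)^j$, the terms decrease in size on both sides of the term $j=m$, and its two neighbors are less than half its size. So the sum has the sign $(-1)^m$.
Since $\zeta_{m+N_k}=\zeta_m/q$, we find $N_k$ distinct zeros of $\Theta_k$ per period, all real and of the sign $(-1)^k$.
The zeros of $\Theta_0$ and $\Theta_n$ have the signs $1$ and $(-1)^n$ by their definition. This proves the first claim.

Now fix the $q_f$ for $f\neq f_0$, so that $\Phi$ is fixed.
On the gap $0$ of the cut $t$ we have $H=tN_k$.
Hence along these gaps $h_1-h_0$ jumps by $1$ in the strip $[0,1]$, and $h_{-1}-h_0$ jumps by $-1$ in the strip $[-1,0]$.
So $\mathsf w_1/\mathsf w_0$ does not depend on $q$, and $\mathsf w_{-1}/\mathsf w_0$ is proportional to $q$.
As $q\to0$, the term $\vartheta_0$ therefore dominates the sum of all the others on $|z|=q^{1/2}$.
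For $k=0,n$ the claim is clear, since the $x_e$ do not depend on $q$.
\end{proof}

\subsubsection{}
Let $\mathcal U$ be a small complex neighborhood of a point satisfying both conclusions of Proposition \ref{prop_generic}, and let $R$ be the value of $q^{1/2}$ at that point.
For $0<k<n$, index the zeros of $\Theta_k$ in $R<|z|<R/|q|$ as $x_e$ ($e\in\E_k$) in any way.
Since the winding number is zero, we have
\begin{equation}\label{eq_theta}
\Theta_k(z)=\mathrm{const}\cdot\prod_{e\in\E_k}\theta(z/x_e)\qquad(0\leq k\leq n).
\end{equation}
Let $\Delta_k^\sharp$ be the minor obtained from $\Delta_k$ by replacing the row $k$ with the row $k+1$.
For $x\in\Sigma_k:=\bigsqcup_{e\in\E_k}\Sigma_e$ ($0<k<n$), let $r(x)$ be the residue of $\Delta_k^\sharp/\Delta_k$ at $x$.

\begin{defn}\label{defn_change}
Put $\xi_p:=\alpha_1\cdots\alpha_k$ for the lowest point $p$ of $P$ over $k$, and define the other $\xi_p$ by $\xi_{p'}=-x_e\xi_p$.
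Let $Q$ be the corresponding K\"ahler parameters. For $e\in\E^\circ$ we put
\[
\eta_e:=r(x_e)\prod_{e'<e}\theta(x_e/x_{e'})^{c_{ee'}},\qquad \eta_e^\vee:=(-1)^{\varphi_e}\eta_e/Q_e.
\]
\end{defn}
Zeros and residues of minors are used as coordinates in a similar way in \cite{GKLO}.

\section{Factorization of the Szeg\H{o}-Widom constant}\label{sec_widom}
We fix weights in $\mathcal U$.
A point of $\Sigma_k$ is called {\it outer} or {\it inner} according to its position relative to the circle $|z|=R$, and we put $\eps_x:=1$ or $-1$ accordingly.

\subsection{Gauss decomposition}
Write $C=LGU$, where $L$ and $U$ are lower and upper unitriangular $n\times n$ matrices and $G=\diag(\Theta_k/\Theta_{k-1})$.
Then $r(x)$ is the residue of $L_{k+1,k}$ at $x\in\Sigma_k$. Let $s(x)$ be the residue of $U_{k,k+1}$.

\begin{lem}\label{lem_gauss}
Let $0<k<n$ and $x\in\Sigma_k$.
\begin{enumerate}
\item The column $k$ of $L$ has only simple poles, which lie in $\Sigma_k$. Its residue at $x$ is $r(x)$ times the column $k+1$. The same holds for the rows of $U$ and $s(x)$.
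\item $r(x)s(x)=-\Theta_{k-1}(x)\Theta_{k+1}(x)\big/\bigl(x\Theta_k'(x)\bigr)^2$.
\item $r(qx)=(\alpha_k/\alpha_{k+1})\,x^{\nu_{k+1}-\nu_k}\,r(x)$ and $s(qx)=(\beta_{k+1}/\beta_k)\,x^{\mu_k-\mu_{k+1}}\,s(x)$.
\item There is $\gamma<1$ such that $L$ and $U$ are $O(|z|^\gamma+|z|^{-\gamma})$ on the circles $|z|=R|q|^m$ \textup{(}$m\in\Z$\textup{)}.
\end{enumerate}
\end{lem}
\begin{proof}
The entry $L_{ik}$ is a minor divided by $\Delta_k$. By the three-term Pl\"ucker relation, $L_{ik}-L_{k+1,k}L_{i,k+1}$ is, up to sign, a minor divided by $\Delta_{k+1}$ for $i>k+1$. This gives (1).
Claim (2) is the Desnanot-Jacobi identity at a zero of $\Delta_k$.

Put $A^\circ:=\diag(\alpha_kz^{-\nu_k})$. By \eqref{eq_conn} we have
\[
L(qz)=A'(z)^{-1}\cdot A^\circ(z)^{-1}L(z)A^\circ(z).
\]
Taking residues gives (3).
As $z\to0$, this linear map on lower triangular matrices has a limit by \eqref{eq_AB}. The nonzero eigenvalues of the limit are ratios $\alpha_l/\alpha_k$ with $\nu_k=\nu_l$.
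By Lemma \ref{lem_ineq} they are less than $|q|^{-1}$ in absolute value.
The same holds for the inverse map as $z\to\infty$, because $A^\circ A'(A^\circ)^{-1}$ is a polynomial in $z^{-1}$.
This gives (4). The argument for $U$ is the same, with $B$ in place of $A$.
\end{proof}

We put $C^\vee(z):=C(q/z)$ and consider it on the circle $|z|=|q|/R$.
It satisfies \eqref{eq_theta} and Lemma \ref{lem_gauss} with the same slopes and with
\begin{equation}\label{eq_dual}
x_e^\vee=x_e^{-1},\quad\alpha_k^\vee=\alpha_k^{-1},\quad\beta_k^\vee=\beta_k^{-1},\quad r^\vee(x)=-r(q/x).
\end{equation}

\subsection{Two determinants}
Write $G=G_+G_-$, where $G_+$ collects the factors $\theta^+$ of \eqref{eq_theta} and $G_-$ collects the factors $\theta^-$ and the constants. Put
\[
L':=G_-^{-1}LG_-,\qquad U':=G_+UG_+^{-1},
\]
so that $C=G_-L'U'G_+$.
A unitriangular loop has Wiener-Hopf factorizations in both orders with unitriangular factors, as one sees by solving for one diagonal at a time.
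Write $L'=L_-L_+$ and $U'=U_-U_+$, where $+$ means holomorphic inside the circle, and normalize by $L_+(0)=U_-(\infty)=1$.

The space $U'\HH_+=U_-\HH_+$ is the graph of a trace class operator $\mathsf a\colon\HH_+\to\HH_-$.
Likewise $L'^{-1}\HH_-=L_+^{-1}\HH_-$ is the graph of $\mathsf b\colon\HH_-\to\HH_+$. We put
\[
\tau(C):=\det(1-\mathsf b\mathsf a).
\]
This does not change if constants are moved between $G_+$ and $G_-$.

\begin{prop}\label{prop_factor}
\[
\mathcal{E}(C)=\tau(C)\,\tau(C^\vee)\prod_{e,e'\in\E}M(x_{e'}/x_e)^{c_{ee'}}.
\]
\end{prop}
\begin{proof}
For $F\in\HH_+$ we have $F+\mathsf aF\equiv(1-\mathsf b\mathsf a)F$ modulo $L_+^{-1}\HH_-$. Hence $T(L_+U_-)=T(L_+)(1-\mathsf b\mathsf a)T(U_-)$, and
\[
T(C)=\mathfrak L\,(1-\mathsf b\mathsf a)\,\mathfrak U,\qquad \mathfrak L:=T(G_-L_-)T(L_+),\quad\mathfrak U:=T(U_-)T(U_+G_+).
\]
Put $L'':=G_+^{-1}LG_+$ and $U'':=G_-UG_-^{-1}$. The same argument for $C^{-1}=G_-^{-1}U''^{-1}L''^{-1}G_+^{-1}$ gives
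\[
T(C^{-1})=\mathfrak U'\,(1-\mathsf b'\mathsf a')\,\mathfrak L',
\]
where $\mathsf a'$ and $\mathsf b'$ have the graphs $L''^{-1}\HH_+$ and $U''\HH_-$.
The map $F(z)\mapsto z^{-1}F(q/z)$ exchanges $\HH_+$ and $\HH_-$. It turns $\mathsf b'$ and $\mathsf a'$ into the operators $\mathsf a$ and $\mathsf b$ of $C^\vee$.
So $\det(1-\mathsf b'\mathsf a')=\tau(C^\vee)$.

The operators $\mathfrak L,\mathfrak L'$ are invertible and block lower triangular, and $\mathfrak U,\mathfrak U'$ are invertible and block upper triangular.
Comparing symbols and diagonal blocks, we see that $\mathfrak U\mathfrak U'$ and $\mathfrak L'\mathfrak L$ differ from $T(G_+)T(G_-^{-1})$ and $T(G_+^{-1})T(G_-)$ by strictly block triangular operators of trace class.
Such differences contribute factors of determinant $1$. Therefore
\[
\mathcal{E}(C)=\det\bigl((1-\mathsf b\mathsf a)\,\mathfrak U\mathfrak U'\,(1-\mathsf b'\mathsf a')\,\mathfrak L'\mathfrak L\bigr)=\tau(C)\,\tau(C^\vee)\,\mathcal{E}(G).
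\]
For a scalar symbol, $\mathcal{E}(g)=\exp\sum_{m\geq1}m(\log g)_m(\log g)_{-m}$.
So a pair of factors $\theta^+(z/x_e)$ and $\theta^-(z/x_{e'})$ contributes $M(x_{e'}/x_e)$, and its total exponent in $\mathcal{E}(G)$ is $c_{ee'}$.
\end{proof}

\subsection{Expansion over the zeros}
A finite subset $W\subset\bigsqcup_{0<k<n}\Sigma_k$ is called {\it neutral} if $\sum_{x\in W\cap\Sigma_k}\eps_x=0$ for each $k$.
For $x\in\Sigma_e$ and $y\in\Sigma_{e'}$, we write $c_{xy}$ or $c_{xe'}$ for $c_{ee'}$.

\begin{prop}\label{prop_gas}
We have the absolutely convergent expansion
\begin{equation}\label{eq_gas}
\tau(C)=\sum_{W\text{ neutral}}\ \prod_{x\in W}x\,\Bigl(r(x)\prod_{e'\in\E}\theta^-(x/x_{e'})^{c_{xe'}}\Bigr)^{\eps_x}\prod_{\{x,y\}\subset W}(x-y)^{\eps_x\eps_yc_{xy}}.
\end{equation}
Here the vanishing factor of $\theta^-$ at an inner point is omitted. For a pair with $c_{xy}=-1$ we take $x\in\Sigma_k$ and $y\in\Sigma_{k+1}$.
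\end{prop}
\begin{proof}
Let $\rho(u)$ be minus the residue of $L'_{k+1,k}$ at an outer point $u\in\Sigma_k$. Let $\rho(v)$ be the residue of $U'_{k,k+1}$ at an inner point $v\in\Sigma_k$.
By Lemma \ref{lem_gauss} (2), there are constants $g_k$ such that
\begin{equation}\label{eq_rho}
\rho(x)=-\Bigl(g_k\,r(x)\prod_{e'}\theta^-(x/x_{e'})^{c_{xe'}}\Bigr)^{\eps_x}\qquad(x\in\Sigma_k).
\end{equation}
For $x\in\Sigma_k$, we put $(\iota(x),o(x)):=(k,k+1)$ if $x$ is outer and $(k+1,k)$ if $x$ is inner. Define a matrix $K$ by
\[
K_{xy}:=\rho(x)\,\frac{y}{x-y}\quad\text{if }\iota(x)=o(y),\qquad K_{xy}:=0\quad\text{otherwise}.
\]
We will show that $\tau(C)=\det(1-K)$, and then expand this determinant.

\smallskip
{\it Step 1: estimates.}
There are $\gamma_k,\gamma_k'\in(0,1)$ and $\delta>0$ such that
\begin{equation}\label{eq_sum}
\sum_{u\in\Sigma_k\text{ outer}}|\rho(u)|\,|u|^{\gamma_{k+1}-\gamma_k+\delta}<\infty,\qquad\sum_{v\in\Sigma_k\text{ inner}}|\rho(v)|\,|v|^{\gamma'_k-\gamma'_{k+1}-\delta}<\infty.
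\end{equation}
Indeed, $|\rho(u)|$ is comparable with $|r(u)|$. If $\nu_k<\nu_{k+1}$, this decreases faster than any power of $|u|$ by Lemma \ref{lem_gauss} (3).
Otherwise it is comparable with $|u|^{a_k-a_{k+1}}$, where $|\alpha_k|=|q|^{a_k}$.
On each run of equal $\nu_k$, the $a_k$ lie in an interval of length less than $1$ by Lemma \ref{lem_ineq}.
So we can take $\gamma_k=a_k-2k\delta+\mathrm{const}$ on that run. The $\gamma'_k$ are obtained from the $\beta_k$ in the same way.

By non-degeneracy, $|K_{xy}|\leq\mathrm{const}\cdot|\rho(x)|\,|y/x|^a$ for every $a\in[0,1]$.
On $\Sigma_k$, put $\psi(u):=|u|^{-\gamma_{k+1}-\delta}$ for outer points and $\psi(v):=|v|^{\delta-\gamma_k'}$ for inner points.
For $x\in\Sigma_k$, take $a=\gamma_k$, $1$, $0$ or $\gamma'_{k+1}$ according as $(\eps_x,\eps_y)$ is $(+,+)$, $(+,-)$, $(-,+)$ or $(-,-)$. Then \eqref{eq_sum} gives
\[
\sum_{x,y}|K_{xy}|\,\psi(y)/\psi(x)<\infty.
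\]
So $\det(1-K)$ is the absolutely convergent sum of the principal minors of $-K$.

\smallskip
{\it Step 2: reduction to finitely many poles.}
Outside the circle, $L_+=L_-^{-1}L'$ has the growth of Lemma \ref{lem_gauss} (4) and satisfies the residue relation (1) with $-\rho$ in place of $r$.
Apply the Cauchy formula to $(L_+-1)/z$ on large circles. For the columns $\mathbf l_k$ of $L_+$ and the standard basis $\mathbf e_k$, we get
\[
\mathbf l_k(z)=\mathbf e_k-\sum_{u\in\Sigma_k\text{ outer}}\rho(u)\,\mathbf l_{k+1}(u)\,\frac{z}{z-u}.
\]
Now set $\rho=0$ outside a finite set and define the columns by the same recursion.
By \eqref{eq_sum} and descending induction on $k$, they are $O(|z|^{\gamma_k})$ at the outer points of $\Sigma_{k-1}$, uniformly in the finite set.
By dominated convergence, they tend to the columns of $L_+$ uniformly near the circle as the finite set grows.
The same holds for the rows of $U_-$.
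The operators $\mathsf a$ and $\mathsf b$ then converge in trace norm. So it suffices to prove $\tau=\det(1-K)$ for finitely many poles.

\smallskip
{\it Step 3: finitely many poles.}
The space $L_+^{-1}\HH_-$ consists of the functions $F$ outside the circle which vanish at $\infty$ and satisfy the following condition: the only singularities are simple poles of $F_{o(x)}$ at the outer points $x$, with residues $\rho(x)F_{\iota(x)}(x)$.
The space $U_-\HH_+$ is described by the same condition inside the circle.
So $\mathsf a$ and $\mathsf b$ add principal parts $\sum_x\upsilon_x\mathbf e_{o(x)}\,x/(z-x)$ to a given function.
The coefficients $\upsilon_x$ solve linear systems with the matrices $1-K_{--}$ and $1-K_{++}$ respectively, where the signs refer to $\eps$. Hence
\[
\det(1-\mathsf b\mathsf a)=\det\bigl(1-(1-K_{++})^{-1}K_{+-}(1-K_{--})^{-1}K_{-+}\bigr).
\]
Since $K_{++}$ and $K_{--}$ are nilpotent, this is $\det(1-K)$.

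\smallskip
{\it Step 4: principal minors.}
The principal minor of $-K$ on $W$ vanishes unless $\iota$ and $o$ take each value equally often on $W$, that is, unless $W$ is neutral.
In that case it is $\pm\prod x\rho(x)$ times a product of $n$ Cauchy determinants. So it equals
\[
\pm\prod_{x\in W}x\rho(x)\prod_{\{x,y\}}(x-y)^{\eps_x\eps_yc_{xy}}.
\]
To find the sign, regard the points as variables. Pair each outer $u$ with an inner $v$ of the same $\Sigma_k$ and let $v\to u$.
The most singular term of the minor is
\[
\prod(-K_{uv}K_{vu})=\prod uv\rho(u)\rho(v)/(u-v)^2,
\]
and the factors between different pairs tend to $1$. So the sign is $+$.
Finally we substitute \eqref{eq_rho}. The signs and the constants $g_k$ cancel by neutrality.
\end{proof}

\section{Topological vertex via the connection matrix}\label{sec_vertex}
\subsection{From neutral sets to Young diagrams}
\begin{prop}\label{prop_vertex}
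For $Q$ and $\eta$ as in Definition \ref{defn_change}, we have
\[
\T(Q,\eta)=\tau(C)\prod_{e<e'}M(x_{e'}/x_e)^{c_{ee'}}.
\]
\end{prop}
\begin{proof}
Given a neutral set $W$, put $W_e:=W\cap\Sigma_e$ and let $S_e$ be the symmetric difference of $S_e^0$ and $W_e$.
It has the charge $m_e=\sum_{x\in W_e}\eps_x$ and a Young diagram $\lambda^e$.
So the neutral sets correspond bijectively to the pairs $(D,(\lambda^e))$. We compare the two sides term by term.

Put $\pi_e:=\prod_{x\in W_e}x^{\eps_x}$. By the definition of the pairing,
\[
[e',e]:=\frac{\langle S_{e'},S_e\rangle}{\langle S^0_{e'},S^0_e\rangle}=\prod_{y\in W_{e'}}\theta^+(y/x_e)^{\eps_y}\prod_{x\in W_e}\theta^-(x/x_{e'})^{-\eps_x}\prod_{x,y}(1-y/x)^{-\eps_x\eps_y},
\]
where the vanishing factors are omitted if $e=e'$. For $e<e'$ this gives
\[
\prod_{x\in W_e}\theta^-(x/x_{e'})^{\eps_x}\prod_{y\in W_{e'}}\theta^-(y/x_e)^{\eps_y}\prod_{x,y}(x-y)^{\eps_x\eps_y}=\frac{\pi_e^{m_{e'}}}{[e',e]}\prod_{y\in W_{e'}}\theta(y/x_e)^{\eps_y}.
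\]
For $e=e'$, let $b$ be the number of inner points of $W_e$. We have
\[
\prod_{x\neq y}(1-y/x)^{\eps_x\eps_y}=(-1)^{\binom{m_e}{2}+b}\,\pi_e^{-m_e}\prod_xx\prod_{\{x,y\}}(x-y)^{2\eps_x\eps_y}.
\]
Put $\dot\theta(z):=-z\theta'(z)$. With the vanishing factor omitted, $\theta^+\theta^-$ takes the value $\eps_x\dot\theta(x/x_e)$ at $x/x_e$. Hence
\[
\prod_{x\in W_e}x\,\theta^-(x/x_e)^{2\eps_x}\prod_{\{x,y\}\subset W_e}(x-y)^{2\eps_x\eps_y}=(-1)^{\binom{m_e}{2}}\frac{\pi_e^{m_e}}{[e,e]}\prod_{x\in W_e}\dot\theta(x/x_e)^{\eps_x}.
\]

For $x\in\Sigma_e$ we put
\[
\omega_e(x):=r(x)\,\dot\theta(x/x_e)\prod_{e'<e}\theta(x/x_{e'})^{c_{ee'}}.
\]
By the identities above, the term of $W$ in \eqref{eq_gas} is
\begin{equation}\label{eq_term}
\Omega\cdot\prod_{e\in\E^\circ}[e,e]^{-1}\prod_{e<e'}[e',e]^{-c_{ee'}},
\end{equation}
where
\[
\Omega:=(-1)^{\kappa(D)}\prod_{e\in\E^\circ}(-1)^{\binom{m_e}{2}}\pi_e^{l_e}\prod_{x\in W_e}\omega_e(x)^{\eps_x}.
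\]
The sign $(-1)^{\kappa(D)}$ comes from the ordering of the pairs in Proposition \ref{prop_gas}.

It remains to compute $\Omega$. Fix $e\in\E_k$ and $x\in\Sigma_e$.
For a lattice point $\mathsf p$ of height $y$, put $F(\mathsf p):=\xi_{\mathsf p}x^{-y}$. Let $\mathsf p_k$ be the lowest point over $k$.
By Lemma \ref{lem_gauss} (3),
\[
r(x)/r(qx)=F(\mathsf p_{k-1})F(\mathsf p_{k+1})/F(\mathsf p_k)^2.
\]
The ratio $\theta(x/x_{e'})/\theta(qx/x_{e'})=-x/x_{e'}$ is the value of $F$ at the lower end of $e'$ divided by its value at the upper end. The same holds for $\dot\theta$ and $e$.
The segments $e'<e$ fill the three slices from their lowest points up to $p_-$, $p$ and $p_+$. So the product telescopes:
\begin{equation}\label{eq_omega}
\frac{\omega_e(x)}{\omega_e(qx)}=\frac{F(p_-)F(p_+)}{F(p)F(p')}=Q_e\,(-x_e/x)^{\varphi_e}.
\end{equation}

Suppose first that all $\lambda^e$ are empty.
Then $W_e$ consists of the points $x_eq^{-j}$ with $0\leq j<m_e$ or $m_e\leq j<0$. So $\pi_e=x_e^{m_e}q^{-\binom{m_e}{2}}$, and \eqref{eq_omega} gives
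\[
\prod_{x\in W_e}\omega_e(x)^{\eps_x}=\omega_e(x_e)^{m_e}\bigl((-1)^{\varphi_e}Q_e\bigr)^{\binom{m_e}{2}}q^{\varphi_e\binom{m_e+1}{3}}.
\]
Since $\omega_e(x_e)=\dot\theta(1)\eta_e$ and $\sum m_e=0$, we get $\Omega=\eta^D\Zcl_D(Q)$.

Adding a box $(i,j)$ to $\lambda^e$ moves a point of $S_e$ from $qx$ to $x=x_eq^{i-j-m_e}$.
By \eqref{eq_omega}, this multiplies $\Omega$ by
\[
(-1)^{\varphi_e}\cdot Q_eq^{\varphi_em_e-l_e}\cdot q^{\varphi_e(j-i)},
\]
which is the weight of that box in $\Ztv(Qq^D)$.
Moreover, $S_e$ is the Maya diagram of $\lambda^e$ with charge $0$ for the shifted parameter $x_eq^{-m_e}$.
So \eqref{eq_term} is the term of $(D,(\lambda^e))$ in $\T(Q,\eta)$, divided by $\prod_{e<e'}M(x_{e'}/x_e)^{c_{ee'}}$.
\end{proof}

\subsection{Conclusion}
\subsubsection{}
\begin{thm}\label{thm_main}
Take a reduced fence whose polygon has a preferred direction, any face $f_0$, and a resolution $Y$ as in \S\ref{subsec_polygon}.
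For weights in $\mathcal U$, let $Q$, $\eta$ and $\eta^\vee$ be as in Definition \ref{defn_change}. Then
\[
\Znc=M(1)^{\chi(Y)}\cdot\T(Q,\eta)\cdot\T(Q^{-1},\eta^\vee),
\]
and both series converge absolutely.
The functions $Q$ and $\eta$ continue analytically along every path of non-degenerate weights in $\{0<|q_f|<1\}$, and both assertions remain true along the path.
In particular, they hold outside a proper analytic subset, and for all sufficiently small positive weights.
\end{thm}
\begin{proof}
Propositions \ref{prop_gas} and \ref{prop_vertex} apply to $C^\vee$ as well.
By \eqref{eq_dual}, its numbers $\xi_p$ are the inverses of those of $C$, so its K\"ahler parameters are $Q^{-1}$.
Using $\theta(1/z)=\theta(qz)$, $\dot\theta(q)=-\dot\theta(1)$ and \eqref{eq_omega}, we find that its Fourier parameters are
\[
-r(qx_e)\prod_{e'<e}\theta(qx_e/x_{e'})^{c_{ee'}}=\omega_e(qx_e)/\dot\theta(1)=\eta_e^\vee.
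\]
Hence
\[
\T(Q^{-1},\eta^\vee)=\tau(C^\vee)\prod_{e<e'}M(x_e/x_{e'})^{c_{ee'}}.
\]
The formula now follows from Propositions \ref{prop_widom}, \ref{prop_factor} and \ref{prop_vertex}, together with $\sum c_{ee}=\chi(Y)$.

Along a path of non-degenerate weights, the zeros $x_e$ and the residues $r(x_e)$ vary holomorphically, and \eqref{eq_theta} persists.
Keep calling the points of $S_e^0$ inner.
Steps 1 and 4 in the proof of Proposition \ref{prop_gas} and the termwise comparison in Proposition \ref{prop_vertex} do not use the circle, and the estimates are locally uniform.
So both series converge locally uniformly, and the identity continues analytically.
The last assertion follows from Proposition \ref{prop_generic}.
\end{proof}

\subsubsection{}
Now let $P$ be arbitrary, and let $\ell$ be a common denominator of its slopes.
Regard $\ell$ consecutive strips of a fence for $P$ as one strip.
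We get a fence on an $\ell$-fold cover of the torus, whose polygon $P_\ell$ is $P$ stretched vertically by $\ell$.
The polygon $P_\ell$ has a preferred direction, and its toric $3$-fold is a quotient $X/(\Z/\ell\Z)$.
Let $Y_\ell$ be a resolution of it as in \S\ref{subsec_polygon}.

The planar graph and the ground state are unchanged.
So the generating function of the cover specializes to $\Znc$ when each face gets the weight of its image.
Small positive weights of this form are non-degenerate by Proposition \ref{prop_generic}. Thus we have the following:

\begin{cor}\label{cor_all}
Let $X$ be any affine toric Calabi-Yau $3$-fold. Take any reduced fence for $X$ and any framing face. Outside a proper analytic subset of the weights, we have
\[
\Znc=\prod_{m\geq1}(1-q^{\ell m})^{-m\chi(Y_\ell)}\cdot\T(Q,\eta)\cdot\T(Q^{-1},\eta^\vee).
\]
Here $\T$ is the series for $Y_\ell$ with the parameter $q^\ell$, and $Q$, $\eta$ are computed from the transfer matrix $\Phi(z)\Phi(qz)\cdots\Phi(q^{\ell-1}z)$.
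\end{cor}

\subsubsection{}
\begin{ex}
Let $n=1$. Then $X=\{xy=z^{N_0}w^{N_1}\}$, the set $\E^\circ$ is empty, and Theorem \ref{thm_main} becomes the known product formula
\[
\Znc=\prod_{e,e'}M(x_{e'}/x_e)^{c_{ee'}}.
\]
\end{ex}

\begin{ex}
Let $n=2$ and $\sigma=0$, and take the word $\mathsf d_1\mathsf u_1\mathsf u_0\mathsf d_0$. Then $Y$ is local $\PP^1\times\PP^1$.
We have $\E^\circ=\{e<e'\}$ with $\varphi_e=1$, $\varphi_{e'}=-1$, $Q_e=Q_{e'}=Q_{\mathrm b}$ and $x_{e'}/x_e=Q_{\mathrm f}$.
With $\eta:=\eta_{e'}/\eta_e$ we get the series displayed in the introduction.

As a check, we compare the coefficients of $q_{f_0}$ and set the other weights to $1$ in them.
The left-hand side counts the crystals with exactly one atom of the color $f_0$, and there are $5297$ of them.
On the right-hand side, $x_e$ and $x_{e'}$ tend to the roots of $2z^2+9z+2$ as $q\to0$, and
\[
Q_{\mathrm b}=Q_{\mathrm f},\qquad \eta\to-\frac{(1+4x_{e'})(1-Q_{\mathrm f})^2}{(1+4x_e)\,Q_{\mathrm f}}.
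\]
The three factors contribute $4$, $2Q_{\mathrm f}+1/4$ and $2Q_{\mathrm f}^{-1}+21025/4$.
Since $Q_{\mathrm f}+Q_{\mathrm f}^{-1}=73/4$, their sum is $5297$.
\end{ex}

\begin{ex}\label{ex_z3}
Let $G\subset\mathrm{SL}_3(\C)$ be a finite diagonal subgroup.
The hexagonal dimer model of $\C^3/G$ is a fence which consists only of whirls, and $\Znc$ counts plane partitions whose boxes are colored by the characters of $G$.
So Corollary \ref{cor_all} gives a formula for all these generating functions.

Give the box $(i,j,k)$ the color $i+j+k$ modulo $3$. Then $n=3$, $\sigma=2$ and
\[
\Phi(z)=(\Lambda+\Lambda^2)\cdot\diag(1,q_2,q_1q_2),\qquad\Lambda=\begin{pmatrix}0&1&0\\0&0&1\\z^{-1}&0&0\end{pmatrix}.
\]
We have $\ell=3$, and $Y_3$ is a resolution of $\C^3/(\Z/3\Z)^2$. The generating function is
\[
\prod_{m\geq1}\bigl(1-(q_0q_1q_2)^{3m}\bigr)^{-9m}\cdot\T(Q,\eta)\cdot\T(Q^{-1},\eta^\vee),
\]
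where each $\T$ is a sum over one integer and three Young diagrams.
\end{ex}

\begin{thebibliography}{MNOP}
\bibitem[AKMV]{AKMV} M. Aganagic, A. Klemm, M. Mari\~no and C. Vafa, {\it The topological vertex}, Comm. Math. Phys. 254 (2005).
\bibitem[AOVY]{AOVY} M. Aganagic, H. Ooguri, C. Vafa and M. Yamazaki, {\it Wall crossing and M-theory}, arXiv:0908.1194.
\bibitem[BD]{BD} T. Berggren and M. Duits, {\it Correlation functions for determinantal processes defined by infinite block Toeplitz minors}, Adv. Math. 356 (2019).
\bibitem[BG]{BG} G. D. Birkhoff and P. E. Guenther, {\it Note on a canonical form for the linear $q$-difference system}, Proc. Nat. Acad. Sci. USA 27 (1941).
\bibitem[BGM]{BGM} M. Bershtein, P. Gavrylenko and A. Marshakov, {\it Cluster integrable systems, $q$-Painlev\'e equations and their quantization}, JHEP 02 (2018) 077.
\bibitem[Br]{Br} N. Broomhead, {\it Dimer models and Calabi-Yau algebras}, Mem. Amer. Math. Soc. 215 (2012).
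\bibitem[CGL]{CGL} M. Cafasso, P. Gavrylenko and O. Lisovyy, {\it Tau functions as Widom constants}, arXiv:1712.08546.
\bibitem[DR]{DR} H. Desiraju and P. Roffelsen, {\it A tau function for $q$-Painlev\'e VI as a Fredholm determinant}, arXiv:2608.03345.
\bibitem[FM]{FM} V. Fock and A. Marshakov, {\it Loop groups, clusters, dimers and integrable systems}, arXiv:1401.1606.
\bibitem[Ga]{Ga} P. Gavrylenko, {\it Riemann-Hilbert problems, Fredholm determinants, explicit combinatorial expansions, and connection formulas for the general $q$-Painlev\'e III$_3$ tau functions}, arXiv:2501.01419.
\bibitem[GG]{GG} P. Galashin and T. George, {\it Move-reduced graphs on a torus}, arXiv:2212.12962.
\bibitem[GKLO]{GKLO} A. Gerasimov, S. Kharchev, D. Lebedev and S. Oblezin, {\it On a class of representations of the Yangian and moduli space of monopoles}, Comm. Math. Phys. 260 (2005).
\bibitem[GL]{GL} P. Gavrylenko and O. Lisovyy, {\it Fredholm determinant and Nekrasov sum representations of isomonodromic tau functions}, arXiv:1608.00958.
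\bibitem[Gu]{Gu} D. Gulotta, {\it Properly ordered dimers, $R$-charges, and an efficient inverse algorithm}, JHEP 10 (2008) 014.
\bibitem[IK]{IK} A. Iqbal and A.-K. Kashani-Poor, {\it The vertex on a strip}, arXiv:hep-th/0410174.
\bibitem[IU1]{IU} A. Ishii and K. Ueda, {\it A note on consistency conditions on dimer models}, arXiv:1012.5449.
\bibitem[IU2]{IU2} A. Ishii and K. Ueda, {\it Dimer models and the special McKay correspondence}, Geom. Topol. 19 (2015).
\bibitem[KR]{KR} V. Kac and A. Raina, {\it Bombay lectures on highest weight representations of infinite dimensional Lie algebras}, World Scientific, 1987.
\bibitem[LP]{LP} T. Lam and P. Pylyavskyy, {\it Total positivity in loop groups, I: Whirls and curls}, Adv. Math. 230 (2012).
\bibitem[MNOP]{MNOP} D. Maulik, N. Nekrasov, A. Okounkov and R. Pandharipande, {\it Gromov-Witten theory and Donaldson-Thomas theory, I}, Compos. Math. 142 (2006).
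\bibitem[MR]{MR} S. Mozgovoy and M. Reineke, {\it On the noncommutative Donaldson-Thomas invariants arising from brane tilings}, arXiv:0809.0117.
\bibitem[N1]{N1} K. Nagao, {\it Derived categories of small toric Calabi-Yau $3$-folds and counting invariants}, arXiv:0809.2994.
\bibitem[N2]{N2} K. Nagao, {\it Refined open non-commutative Donaldson-Thomas invariants for small crepant resolutions}, arXiv preprint, July 2009.
\bibitem[N3]{N3} K. Nagao, {\it Non-commutative Donaldson-Thomas theory and vertex operators}, Geom. Topol. 15 (2011).
\bibitem[NN]{NN} K. Nagao and H. Nakajima, {\it Counting invariant of perverse coherent sheaves and its wall-crossing}, Int. Math. Res. Not. (2011).
\bibitem[NO]{NO} N. Nekrasov and A. Okounkov, {\it Seiberg-Witten theory and random partitions}, arXiv:hep-th/0306238.
\bibitem[OR]{OR} A. Okounkov and N. Reshetikhin, {\it Correlation function of Schur process with application to local geometry of a random $3$-dimensional Young diagram}, J. Amer. Math. Soc. 16 (2003).
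\bibitem[OY]{OY} H. Ooguri and M. Yamazaki, {\it Crystal melting and toric Calabi-Yau manifolds}, arXiv:0811.2801.
\bibitem[Se]{Se} M. Semenyakin, {\it Topological string amplitudes and Seiberg-Witten prepotentials from the counting of dimers in transverse flux}, arXiv:2206.02162.
\bibitem[Sz]{Sz} B. Szendr\H{o}i, {\it Non-commutative Donaldson-Thomas invariants and the conifold}, Geom. Topol. 12 (2008).
\bibitem[T]{Tsys} {\it Counting colored plane partitions via T-systems}, arXiv:2612.42197.
\bibitem[W]{W} H. Widom, {\it Asymptotic behavior of block Toeplitz matrices and determinants. II}, Adv. Math. 21 (1976).
\bibitem[Y]{Y} B. Young, {\it Computing a pyramid partition generating function with dimer shuffling}, J. Combin. Theory Ser. A 116 (2009).
\bibitem[YB]{YB} B. Young, with an appendix by J. Bryan, {\it Generating functions for colored 3D Young diagrams and the Donaldson-Thomas invariants of orbifolds}, Duke Math. J. 152 (2010).
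\end{thebibliography}

\end{document}
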